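\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Global existence, zero $\alpha$ limit and asymptotic stability of peakon sheets for the Euler-Poincar\'e equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study peakon sheets for the Euler-Poincar\'e equations in $\R^N$, $N\ge2$: solutions whose momentum is carried by a closed hypersurface and is normal to it. For star-shaped sheets we prove local existence, and uniqueness among all Lipschitz weak solutions of finite energy. As $\alpha\to0$ the sheets converge, at the sharp rate $\alpha$, to a solution of Whitham's geometrical shock dynamics. Our main result is that for every $N\geq 2$ and $\alpha>0$ the expanding spherical peakon is asymptotically stable. Every nearby sheet, with no symmetry, stays smooth for all time and becomes round, with radius of order $t^{2/(N+1)}$. In the plane we prove the same for large data. In particular, every sufficiently large dilate of a smooth closed curve of positive curvature, with constant amplitude, gives a global solution.
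\end{abstract}

\section{Introduction}
The subject of this paper is the system of Euler-Poincar\'e equations in $\R^N$, $N\ge2$,
$$
(EP)\quad\left\{\begin{aligned}
&\partial_t\bm+(\bu\cdot\nabla)\bm+(\nabla\bu)^\top\bm+(\dv\bu)\bm=0,\\
&\bm=(1-\alpha\Delta)\bu,\qquad \bu(x,0)=\bu_0(x),
\end{aligned}\right.
$$
for a velocity $\bu$ and a momentum $\bm$, with $\alpha>0$. The system goes back to Holm, Marsden and Ratiu \cite{HMR}. It describes the geodesics of the $H^1$ metric on the diffeomorphism group, and is used in shallow water theory and in template matching.

For $N=1$, (EP) is the Camassa-Holm equation \cite{CH}. Its basic solutions are the peakons, whose momentum is a point mass, and these are stable \cite{CS}. For $N\ge2$ a point mass has infinite energy, and the role of the peakons is taken by solutions whose momentum lies on a moving hypersurface. Holm and Marsden \cite{HM} derived their formal dynamics from a momentum map. In the simulations of Holm and Staley \cite{HS} such fronts emerge from smooth data and dominate the evolution. We refer to \cite{HPS} for circular fronts, to \cite{LY} for periodic peakons, and to \cite{CDM} for particle methods.

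The rigorous theory for $N\ge2$ has mostly concerned more regular solutions. Local well-posedness is proved in \cite{GB,CL}. Chae and Liu \cite{CL} also obtained a blow-up criterion, a Liouville theorem, and convergence as $\alpha\to0$ to a smooth solution of the equation with $\alpha=0$. See \cite{LiYin} for a refinement of this limit, and \cite{Gu} for its failure after a shock when $N=1$. Blow-up for $\alpha>0$ was proved by Li, Yu and Zhai \cite{LYZ}; see also \cite{BPV,LYZh}. The global solutions known to us in a uniqueness class are radial \cite{LYZ} or depend on one space variable \cite{LYZhu}. The velocity of a front is only Lipschitz, and we know of no earlier well-posedness or nonlinear stability theorem for curved fronts without symmetry.

The paper is arranged as follows. In Section 2 we write down the equations of a sheet and state the local existence and uniqueness theorem. In Section 3 we prove energy estimates that are uniform in $\alpha$. They rest on an exact formula for the linearized equations and on a symmetrizer built from the single layer potential. The strategy is modelled on the justification of the shallow water limit for water waves \cite{La}.

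In Section 4 we identify the zero $\alpha$ limit of a sheet. It is not the equation (EP) with $\alpha=0$. It is a geometric flow, which is a case of Whitham's shock dynamics \cite{Wh} and is also the geodesic equation of the $L^2$ metric on hypersurfaces \cite{MM}.

In Section 5 we prove the main results: asymptotic stability of expanding spheres in all dimensions (Theorem \ref{t3}), and global existence for large convex curves (Theorem \ref{t4}). For an expanding sheet of radius $R$, the limit $t\to\infty$ is a zero $\alpha$ limit with parameter $\alpha/R^2$. We combine decay of low norms, which comes from the limit flow, with slow growth of high norms, in the spirit of \cite{KP}. The proof of the local theorem is in the Appendix.

Stability is meant throughout within the invariant class of sheets with normal momentum. We do not treat perturbations that add tangential momentum, or momentum off the sheet.

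\section{Preliminaries and local existence}

Put $\ep=\sqrt\alpha$, $d=N-1$, and
$$
\langle\bu,\bv\rangle_\alpha=\int_{\R^N}(\bu\cdot\bv+\alpha\nabla\bu:\nabla\bv)\,dx,\qquad
\Theta_{ij}=\frac{\delta_{ij}}2(|\bu|^2+\alpha|\nabla\bu|^2)-\alpha\,\partial_i\bu\cdot\partial_j\bu .
$$
Where $\bu$ is smooth, $\sum_j\partial_j\Theta_{ij}=\partial_i\bu\cdot\bm$. The following is the weak formulation of \cite{CL}, restricted to Lipschitz fields.

\begin{defin}
A field $\bu\in L^\infty(0,T;H^1\cap W^{1,\infty}(\R^N))$ is a Lipschitz weak solution of (EP) if for all vector fields $\phi\in C_0^\infty(\R^N\times[0,T))$
\begin{equation}\label{weak}
\int_0^T\Big(\langle\bu,\phi_t+\bu\cdot\nabla\phi\rangle_\alpha+\int_{\R^N}\Theta:\nabla\phi\,dx\Big)dt+\langle\bu_0,\phi(0)\rangle_\alpha=0 .
\end{equation}
\end{defin}

Let $g$ be $2\ep$ times the decaying fundamental solution of $1-\alpha\Delta$. Let $\Gamma$ be a smooth closed hypersurface with outer normal $\bn$ and mean curvature $\kappa=\dv_\Gamma\bn$. For smooth $f$ the potential
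$$\cS f(x)=\int_\Gamma g(x-y)f(y)\,dS(y)$$
is continuous, smooth up to $\Gamma$ from each side, and exponentially decaying. Its normal derivative jumps by $-2f/\ep$ (see \cite{Mc}). We write $\{\cdot\}$ for the average of the two traces on $\Gamma$, and set
$$
Sf=\cS f|_\Gamma,\qquad Kf=\{\dv\cS(f\bn)\},\qquad K'f=\{\partial_{\bn}\cS f\}.
$$
The kernels of $K$ and $K'$ are $\nabla g(x-y)\cdot\bn(y)$ and $\nabla g(x-y)\cdot\bn(x)$.

\begin{defin}
A peakon sheet is a smooth family of closed hypersurfaces $\Gamma(t)$ and functions $p(t)>0$ on $\Gamma(t)$ such that, with
$$\bu=\cS(p\bn),\qquad\mbox{that is,}\qquad\bm=2\ep\,p\,\bn\,\delta_\Gamma,$$
the points $X$ of $\Gamma$ and the amplitude $p$ evolve by
\begin{equation}\label{sheet}
\frac{dX}{dt}=\bu(X),\qquad\frac{d}{dt}\,p(X)=-p\,\{\dv\bu\}=-p\,Kp .
\end{equation}
\end{defin}
The normalization is such that a plane sheet with constant $p$ has $\bu=p\bn\,e^{-\mathrm{dist}(x,\Gamma)/\ep}$.

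We consider star-shaped sheets and write
$$\Gamma=\{r(\omega)\omega:\ \omega\in\Sd\},\qquad r=e^a,\qquad p=e^b,\qquad z=(a,b).$$
Then $\bn=(\omega-\nabla_\omega a)/J$ with $J=(1+|\nabla_\omega a|^2)^{1/2}$, and (\ref{sheet}) becomes
\begin{equation}\label{F}
z_t=F_\ep(z):=\Big(r^{-1}\bu\cdot(\omega-\nabla_\omega a),\ -r^{-1}\bu\cdot\nabla_\omega b-Kp\Big),\qquad\bu=S(p\bn).
\end{equation}
The map $F_\ep$ commutes with rotations. For constants $s,\mu$ it satisfies
\begin{equation}\label{scal}
F_\ep(a+s,b+\mu)=e^{\mu-s}F_{\ep e^{-s}}(a,b).
\end{equation}
We denote by $\|\cdot\|_j$ the norm of $H^j(\Sd)$, and by $\Pi$ the projection onto functions of mean zero.

\begin{thm}\label{t1}
Let $\alpha>0$ and $z_0\in C^\infty(\Sd;\R^2)$.
\begin{itemize}
\item[(i)] Equation (\ref{F}) has a unique maximal smooth solution on an interval $[0,T_*)$ with $z(0)=z_0$. There is an integer $k_0=k_0(N)$ such that $T_*<\infty$ implies $\limsup_{t\to T_*}\|z(t)\|_{k_0}=\infty$.
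\item[(ii)] For each $T<T_*$, the field $\bu=\cS(p\bn)$ is the only Lipschitz weak solution of (EP) on $[0,T)$ with its initial value. The energy $\langle\bu,\bu\rangle_\alpha=2\ep\int_\Gamma p\,\bu\cdot\bn\,dS$ is conserved.
\end{itemize}
\end{thm}
The proof uses the estimates of the next section, and is given in the Appendix.

\section{Estimates uniform in $\alpha$}

Let $\ep$ range over a bounded interval $(0,\ep^*]$, and put $\Lambda=(1-\ep^2\Delta_\omega)^{1/2}$. We denote by $\Psi^l$ the semiclassical pseudodifferential operators on $\Sd$ of order $l$ with parameter $\ep$. We use the following standard facts \cite[Chapters 4, 9, 14]{Zw}, for $A\in\Psi^l$.
\begin{itemize}
\item Orders add under composition, and $\Lambda^{s}A\Lambda^{-s-l}$ is bounded on $L^2$.
\item The commutator of $A$ with a function is in $\ep\Psi^{l-1}$. Its commutator with a vector field is in $\Psi^l$.
\item If the principal symbol of $A$ is at least $c\langle\xi\rangle^l$, $c>0$, then $\mathrm{Re}\,(Af,f)\ge c'\|\Lambda^{l/2}f\|_{L^2}^2$ for small $\ep$ (G\aa rding's inequality).
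\end{itemize}
Each bound uses finitely many seminorms of the symbol. Let $\cD$ be the differential operators of order at most one, with no factor of $\ep$. Products of classes denote finite sums of products, and $\cB=\cD\Psi^{-2}\cD$. The class $\cB$ is stable under commutators with vector fields.

Our operators depend on $z$. When we say that one belongs to a class, we mean that it and all its derivatives with respect to $z$ are bounded in that class, uniformly in $\ep$. Each seminorm is controlled by finitely many $\omega$-derivatives of $z$ and of the directions of differentiation, and their number does not depend on the order of differentiation in $z$. The same convention applies to coefficients called smooth.

\begin{lem}\label{l1}
We have $S,K,K'\in\Psi^{-1}$, and $S$ has principal symbol $\varrho^{-1}$, where $\varrho=(1+|\xi|_\Gamma^2)^{1/2}$. Moreover
$$
B:=\ep^{-2}(1-S),\qquad\ep^{-2}(K-\kappa/2),\qquad\ep^{-2}(K'+\kappa/2)
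$$
belong to $\cB$. If $\nabla_1,\dots,\nabla_N$ are the components of $\nabla_\Gamma$, then
\begin{equation}\label{Bform}
B\in\sum_i\nabla_i^*\beta\nabla_i+\Psi^{-2}\cD,
\end{equation}
where $\beta\in\Psi^{-2}$ has principal symbol $1/(\varrho(1+\varrho))$.
\end{lem}

\noindent{\it Proof } Away from the diagonal the kernels are smooth and exponentially small in $1/\ep$. Near the diagonal we use a chart, with points $x,x'$ and $y=x-x'$. Let $X,X'$ be the corresponding points of $\Gamma$. Taylor's formula gives
$$|X-X'|^2=y\cdot Ay,\qquad (X-X')\cdot\bn(X')=y\cdot Cy,$$
with smooth symmetric matrices $A(x,x')>0$ and $C(x,x')$. On the diagonal $A$ is the metric of $\Gamma$, and $\mathrm{tr}(CA^{-1})=-\kappa/2$.

For a frozen matrix $A$ let $g_A(y)$ be the value of the radial function $g$ at distance $(y\cdot Ay)^{1/2}$. Integrating the Fourier transform of $g$ in the normal frequency gives
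$$
g_A(y)=\frac1{(2\pi\ep)^{d}}\int e^{iy\cdot\xi/\ep}\,\widehat g_A(\xi)\,d\xi,\qquad
\widehat g_A(\xi)=\frac{(\det A)^{-1/2}}{(1+\xi\cdot A^{-1}\xi)^{1/2}} .
$$
So $S$ has amplitude $\widehat g_{A(x,x')}(\xi)$ times the area density at $x'$. The kernel of $K$ is $y\cdot CA^{-1}\nabla_yg_A$, and $y_i\partial_jg_A$ corresponds to $-\partial_{\xi_i}(\xi_j\widehat g_A)$. The same holds for $K'$, with a matrix that equals $-C$ on the diagonal.

All three amplitudes have order $-1$, are even in $\xi$, and depend smoothly on $z$ in the above sense. Their values at $x=x'$, $\xi=0$ are $1$, $\kappa/2$ and $-\kappa/2$. The left symbols therefore have the form $\sigma_0+\ep\sigma_1+\ep^2\sigma_2$, where $\sigma_j$ has order $-1-j$, $\sigma_0$ is even in $\xi$, and $\sigma_1$ is odd. Hence
$$
\sigma_0(x,\xi)-\sigma_0(x,0)=\sum\sigma^{ij}\xi_i\xi_j,\qquad\sigma_1=\sum\sigma^i\xi_i,
$$
with $\sigma^{ij}$ of order $-2$ and $\sigma^i$ of order $-3$. Each factor $\xi_i$ is quantized as $-i\ep\partial_i$, which gives the three statements about $\cB$. Finally, $1-\varrho^{-1}=|\xi|_\Gamma^2/(\varrho(1+\varrho))$ and $\Delta_\Gamma=\sum\nabla_i^2$, which gives (\ref{Bform}). $\square$

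\medskip
Define $F_0$ by replacing $S$ with $1$ and $K$ with $\kappa/2$ in (\ref{F}). Lemma \ref{l1} has the following consequence.
\begin{equation}\label{cons}
\parbox{0.85\textwidth}{For each $j$ there is $j'$ such that $F_\ep$ and $\ep^{-2}(F_\ep-F_0)$, with all their derivatives, are bounded from bounded sets of $H^{j'}$ to $H^j$, uniformly in $\ep$.}
\end{equation}

We next linearize (\ref{F}). Put $\chi=pr/J$ and $\bw=r^{-1}(\bu-(\bu\cdot\omega)\omega)$.

\begin{lem}\label{l2}
For $v=(f,h)$,
\begin{equation}\label{lin}
DF_\ep(z)v=-\bw\cdot\nabla_\omega v+\big(p\chi^{-1}S(ph),\,-B(\chi f)\big)+\mathcal Rv,
\end{equation}
where $\mathcal R_{11},\mathcal R_{22}\in\Psi^0$, $\mathcal R_{12}\in\ep\Psi^{-2}$ and $\mathcal R_{21}\in\Psi^0+\Psi^{-1}\cD$.
\end{lem}

\noindent{\it Proof } Under the variation $v$, the point $r\omega$ moves by $Y=rf\omega=\zeta\bn+\mathbf t$. Here $\zeta=rf/J$, so that $p\zeta=\chi f$, and $\mathbf t$ is $f$ times a smooth tangent field. Put $q=ph-\mathbf t\cdot\nabla_\Gamma p$. For a smooth vector field $\phi$, the variation of $\int_\Gamma p\,\phi\cdot\bn\,dS$ is
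$$\int_\Gamma(q\,\phi\cdot\bn+\zeta\,\phi\cdot\nabla_\Gamma p+p\zeta\dv\phi)\,dS .$$
Hence the variation of $\bu$ at a fixed point off $\Gamma$ is
$$\dot\bu=\cS(q\bn+\zeta\nabla_\Gamma p)-\nabla\cS(p\zeta).$$
The restrictions of $\bu$ to the two sides of $\Gamma$ depend smoothly on $z$ up to the boundary, as one sees by pulling the transmission problem back to a fixed domain. So the variations at fixed $\omega$ are
$$\delta\bu=\{\dot\bu+Y\cdot\nabla\bu\},\qquad\delta(Kp)=\{\dv\dot\bu+Y\cdot\nabla\dv\bu\}.$$

We have $\{\nabla\cS\}=\nabla_\Gamma S+\bn K'$. Off $\Gamma$ we have $\Delta\cS=\ep^{-2}\cS$, and $\dv\cS\bv=\cS\dv_\Gamma\bv$ for tangent fields $\bv$. Let $M_{ij}=n_j\partial_i-n_i\partial_j$, which are tangential derivatives. Integration by parts gives $\partial_iu_j-\partial_ju_i=\cS(M_{ij}p)$. Since $\partial_i\dv\bu=\Delta u_i+\sum_j\partial_j(\partial_iu_j-\partial_ju_i)$, we obtain the classical identity of Maue,
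$$
\{\partial_{\bn}\dv\bu\}=\ep^{-2}\,\bn\cdot S(p\bn)-\tfrac12\sum M_{ij}SM_{ij}p .
$$
Here $\ep^{-2}\bn\cdot S(p\bn)=\ep^{-2}p-\bn\cdot B(p\bn)$. The two singular terms $\ep^{-2}p\zeta$ and $-\ep^{-2}S(p\zeta)$ in $\delta(Kp)$ combine to give $B(p\zeta)$. Thus
\begin{align*}
\delta\bu&=S(q\bn+\zeta\nabla_\Gamma p)-\nabla_\Gamma S(p\zeta)-\bn K'(p\zeta)+\mathbf c_1f,\\
\delta(Kp)&=B(p\zeta)+Kq+S\dv_\Gamma(\zeta\nabla_\Gamma p)+c_2f,
\end{align*}
where $\mathbf c_1,c_2$ are smooth, uniformly in $\ep$, by Lemma \ref{l1}. By (\ref{F}), the two components of $DF_\ep(z)v$ are
$$
-\bw\cdot\nabla_\omega f+\frac Jr\,\bn\cdot(\delta\bu-f\bu)
\quad\mbox{and}\quad
-\bw\cdot\nabla_\omega h-\frac1r(\delta\bu-f\bu)\cdot\nabla_\omega b-\delta(Kp).
$$
In the first one the term $\nabla_\Gamma S(p\zeta)$ drops out, being tangent to $\Gamma$. Also $J/r=p/\chi$, and $\bn\cdot S(q\bn)=Sq+\sum n_i[S,n_i]q$ with $[S,n_i]\in\ep\Psi^{-2}$. This gives (\ref{lin}). $\square$

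\medskip
Let $\Omega$ stand for any of the rotation fields $x_i\partial_j-x_j\partial_i$, $i<j$. They commute with $\Delta_\omega=\sum\Omega^2$. Define
$$
\|f\|_+^2=\|f\|_{L^2}^2+\sum\|\Lambda^{-1}\Omega f\|_{L^2}^2,\qquad\|h\|_-=\|\Lambda^{-1/2}h\|_{L^2},
$$
$$
\|(f,h)\|_{\cX}^2=\|f\|_+^2+\|h\|_-^2,\qquad\|v\|_{\cX^j}=\|(1-\Delta_\omega)^{j/2}v\|_{\cX}.
$$
Then $c\|v\|_{j-1}\le\|v\|_{\cX^j}\le C\|v\|_{j+1}$, uniformly in $\ep$. The calculus gives the following bounds.
\begin{itemize}
\item Operators in $\Psi^0$ are bounded for $\|\cdot\|_+$ and for $\|\cdot\|_-$.
\item Operators in $\Psi^{-1}\cD$ map $\|\cdot\|_+$ to $L^2$, and those in $\ep\Psi^{-2}$ map $\|\cdot\|_-$ to $\|\cdot\|_+$.
\item The bilinear form of an operator in $\cB$ is bounded for $\|\cdot\|_+$. That of an operator in $\Psi^{-1}$ is bounded for $\|\cdot\|_-$.
\end{itemize}
In particular $\mathcal R$ is bounded on $\cX$. The other terms of (\ref{lin}) are bounded from $\cX^1$ to $\cX$. Differentiating (\ref{lin}) in $z$, we find an integer $k_*=k_*(N)$ such that for all $\nu\ge1$, on bounded sets of $C^{k_*}$,
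\begin{equation}\label{multi}
\|D^\nu F_\ep(z)[v_1,\dots,v_\nu]\|_{\cX}\le C_\nu\|v_\nu\|_{\cX^1}\prod_{i<\nu}\|v_i\|_{C^{k_*}} .
\end{equation}
We take $k_*$ large enough for the next lemma as well.

\begin{lem}\label{l3}
For every $M$ there are $\ep_0,C_0>0$ with the following property. Let $z(t)$ and $\ep(t)\le\ep_0$ satisfy $\|z\|_{C^{k_*}}+\|z_t\|_{C^{k_*}}+|\ep'|/\ep\le M$. Then there is a time-dependent quadratic form $\cE$, with $C_0^{-1}\|v\|_{\cX}^2\le\cE(v)\le C_0\|v\|_{\cX}^2$, such that smooth solutions of $v_t=DF_\ep(z)v+G$ satisfy
\begin{equation}\label{en}
\frac{d}{dt}\cE(v)\le C_0\big(\cE(v)+\cE(v)^{1/2}\|G\|_{\cX}\big).
\end{equation}
\end{lem}

\noindent{\it Proof } For $v=(f,h)$ put $\varphi=\chi f$ and $\psi=ph$. By Lemma \ref{l2},
$$
\varphi_t+\bw\cdot\nabla_\omega\varphi=pS\psi+G_1,\qquad\psi_t+\bw\cdot\nabla_\omega\psi=-pB\varphi+G_2,
$$
with $\|G_1\|_++\|G_2\|_-\le C(\|v\|_{\cX}+\|G\|_{\cX})$. The operators $S$ and $B$ are symmetric for the inner product $(\cdot,\cdot)$ of $L^2(\Gamma,dS)$. Set
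$$\cE(v)=(B\varphi,\varphi)+C_*(\varphi,\varphi)+(S\psi,\psi).$$
By Lemma \ref{l1} and G\aa rding's inequality, $\cE$ is equivalent to $\|\cdot\|_{\cX}^2$ when $C_*$ is large and $\ep_0$ is small.

In $d\cE/dt$ the leading terms cancel exactly:
$$2(B\varphi,pS\psi)-2(S\psi,pB\varphi)=0 .$$
The term $2C_*(\varphi,pS\psi)$ and the terms with $G_1,G_2$ are bounded by the right side of (\ref{en}). After an integration by parts, the transport terms involve only commutators of $\bw\cdot\nabla_\omega$ with $B$ and $S$, and smooth multiples of $B$, $S$ and $1$. The commutators lie in $\cB$ and $\Psi^{-1}$, so these terms are bounded by $C\cE$.

It remains to differentiate $B$, $S$ and $dS$ in time. Their derivatives in $a$ stay in the same classes. Derivatives in $\log\ep$ reduce to these, because replacing $\ep$ by $\ep e^{-s}$ has the same effect on $S$ as replacing $a$ by $a+s$. $\square$

\medskip
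In the next estimate it is essential that $C_0$ does not depend on $k$.

\begin{prop}\label{p1}
There is an integer $k_0=k_0(N)$ with the following property. Let $z$ be a smooth solution of $z_t=F_{\ep(t)}(z)+c(t)$, where $c(t)$ is constant on $\Sd$, and suppose that $\|z\|_{k_0}+|c|+|\ep'|/\ep\le M$. Assume that either
\begin{itemize}
\item[(a)] $\ep(t)\le\ep_0(M)$, or
\item[(b)] $\ep(t)$ stays in a compact set $I\subset(0,\infty)$.
\end{itemize}
Then for every $k\ge k_0^2$
\begin{equation}\label{high}
\|\Pi z(t)\|_{k-1}\le C_k\|\Pi z(0)\|_{k+1}\exp\Big(C_0t+C_k\int_0^t\|\Pi z\|_{k_0}\,dt'\Big).
\end{equation}
Here $C_0$ depends only on $N$ and $M$, and on $I$ in case (b). The constant $C_k$ depends in addition on $k$.
\end{prop}

\noindent{\it Proof } (a) For a word $\Omega^\gamma$ in the rotation fields, let $|\gamma|$ be its length. Put
$$|z|_j^2=\|(-\Delta_\omega)^{j/2}z\|_{\cX}^2=\sum_{|\gamma|=j}\|\Omega^\gamma z\|_{\cX}^2,\qquad j\geq1.$$
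These quantities depend only on $\Pi z$, and are increasing and log-convex in $j$. Choose $k_0=l+1$ so large that $\|z\|_{k_0}$ controls $z$ and $F_\ep(z)$ in $C^{k_*}$, and that $\|\Omega^\gamma z\|_{C^{k_*}}\le C_\gamma|z|_{|\gamma|+l-1}$ for $|\gamma|\geq1$.

Let $|\gamma|=k$. Since $F_\ep$ commutes with rotations,
$$(\Omega^\gamma z)_t=DF_\ep(z)\Omega^\gamma z+G_\gamma .$$
Here $G_\gamma$ is a sum of terms $D^\nu F_\ep(z)[\Omega^{\gamma_1}z,\dots,\Omega^{\gamma_\nu}z]$ with $\nu\ge2$, where the lengths $1\le j_1\le\dots\le j_\nu$ of the words add up to $k$. By (\ref{multi}), such a term is bounded in $\cX$ by
$$C_k\,|z|_{j_\nu+1}\prod_{i<\nu}|z|_{j_i+l-1}.$$
All indices here are at most $k$. We bound each factor $|z|_j$ by $|z|_l^{1-\vartheta}|z|_k^{\vartheta}$ with $\vartheta=(j-l)_+/(k-l)$. The exponents $\vartheta$ add up to
$$\frac{\max\{k-l-\nu+2,\ k-j_\nu-\nu+1\}}{k-l}\le1,$$
because $\nu\ge2$, and because $\nu j_\nu\ge k\ge l^2$ forces $j_\nu+\nu-1\ge l$. Hence $\|G_\gamma\|_{\cX}\le C_k|z|_l|z|_k$. By Lemma \ref{l3}, $E_k=\sum_{|\gamma|=k}\cE(\Omega^\gamma z)$ satisfies
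$$E_k'\le(C_0+C_k\|\Pi z\|_{k_0})E_k,$$
and (\ref{high}) follows.

(b) For $\ep\in I$, Lemma \ref{l2} shows that $DF_\ep(z)+\bw\cdot\nabla_\omega$ is bounded on $L^2\times L^2$. So (\ref{multi}) and (\ref{en}) hold with $L^2\times L^2$ in place of $\cX$ and with $\cE(v)=\|v\|_0^2$. The same argument applies. $\square$

\section{Zero $\alpha$ limit for peakon sheets}

In geometric terms, the equation $z_t=F_0(z)$ says that $\Gamma$ moves with normal speed $p$, and that along the normal trajectories
\begin{equation}\label{gsd}
\frac{dp}{dt}=-\frac12\kappa p^2,\qquad\mbox{equivalently}\qquad\frac d{dt}\,(p^2\,dS)=0 .
\end{equation}
This is geometrical shock dynamics \cite[Chapter 8]{Wh}, with the area of a ray tube proportional to $p^{-2}$.

\begin{thm}\label{t2}
Let $z_0\in C^\infty(\Sd;\R^2)$. The equation $z_t=F_0(z)$ has a unique local smooth solution $z^0$ with $z^0(0)=z_0$. Let $[0,T]$ be any interval on which $z^0$ is smooth. Then for all small $\alpha$ the sheet $z^\alpha$ with initial value $z_0$ exists on $[0,T]$, and for every $j$
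$$\sup_{0\le t\le T}\|z^\alpha(t)-z^0(t)\|_j\le C_j\,\alpha .$$
\end{thm}

\noindent{\it Remark 4.1 } The rate is sharp. On the unit sphere,
$$S\bn=2\ep^{-1}I_{N/2}(1/\ep)K_{N/2}(1/\ep)\,\bn=\big(1-\tfrac18(N^2-1)\alpha+O(\alpha^2)\big)\bn,$$
where $I_{N/2},K_{N/2}$ are the modified Bessel functions. So for $z_0=0$ the two radii differ by a quantity of order $\alpha t$ for small $t$.

\medskip
\noindent{\it Proof of Theorem \ref{t2} } As long as $\|z^\alpha-z_0\|_{k_0}\le1$, Proposition \ref{p1} bounds all Sobolev norms of $z^\alpha$, uniformly in small $\alpha$. Then (\ref{cons}) gives $\|z^\alpha(t)-z_0\|_{k_0}\le Ct$. By Theorem \ref{t1}(i), the sheets exist and are bounded in $C^\infty$ on a common time interval. By compactness and (\ref{cons}), a subsequence converges to a smooth solution of $z_t=F_0(z)$.

Now let $z^0$ be any smooth solution on $[0,T]$, and put $v=z^\alpha-z^0$. As long as $\|v\|_{k_0}\le1$, all norms of $v$ are again bounded uniformly. We have $v_t=DF_\ep(z^0)v+G$, and by (\ref{cons}) and interpolation,
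$$\|G\|_{j+1}\le C(\alpha+\|v\|_{j'}^2)\le C(\alpha+\|v\|_0\|v\|_{2j'})\le C(\alpha+\|v\|_{\cX^1}).$$
Apply $\Omega^\gamma$ to the equation for $v$, with $|\gamma|\le j$ and $j\ge1$. By (\ref{multi}), the commutators with $DF_\ep(z^0)$ are bounded in $\cX$ by $C\|v\|_{\cX^j}$. Lemma \ref{l3} and Gronwall's lemma give $\|v\|_{\cX^j}\le C_j\alpha$. For small $\alpha$ this improves the assumption $\|v\|_{k_0}\le1$, so the estimate holds on all of $[0,T]$. It also shows that $z^0$ is unique. $\square$

\section{Global existence and asymptotic stability}

Constant $z$ corresponds to a sphere with constant amplitude, the spherical peakon. For a general sheet let $R(t)=e^{s(t)}$, where $s(t)$ is the mean of $a(\cdot,t)$. Put
$$\gamma_0=\min\Big\{1,\frac{N-1}2\Big\},\qquad c_\infty=\Big(\frac{\langle\bu_0,\bu_0\rangle_\alpha}{2\sqrt\alpha\,|\Sd|}\Big)^{1/2}.$$

\begin{thm}\label{t3}
Let $N\ge2$ and $\alpha>0$, and let $z_*$ be constant. There are $k=k(N)$ and $\delta>0$ such that every smooth $z_0$ with $\|z_0-z_*\|_k\le\delta$ gives a global sheet: $T_*=\infty$. Moreover, for every $j$ and every $\gamma<\gamma_0$,
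\begin{equation}\label{round}
\Big\|\frac{r(\cdot,t)}{R(t)}-1\Big\|_{C^j}+\Big\|\frac{R(t)^{(N-1)/2}}{c_\infty}\,p(\cdot,t)-1\Big\|_{C^j}\le C\,R(t)^{-\gamma},
\end{equation}
and
\begin{equation}\label{rad}
R(t)\sim\Big(\frac{N+1}2\,c_\infty t\Big)^{2/(N+1)}\qquad\mbox{as }t\to\infty .
\end{equation}
\end{thm}

\noindent{\it Remark 5.1 } By Theorem \ref{t1}(ii), these data have a global Lipschitz weak solution of (EP), and only one.

\noindent{\it Remark 5.2 } The exponent $\gamma_0$ cannot be increased. For a translated sphere the left side of (\ref{round}) is of order $R^{-1}$. If the conserved momentum $\int_\Gamma p\bn\,dS$ is not zero, it is at least $cR^{-(N-1)/2}$, because $\int_\Gamma\bn\,dS=0$.

\medskip
We first rescale. Let $\mu(t)$ be the mean of $b$, and put $\tilde z=\Pi z$ and $\tilde\ep=\ep e^{-s}$. Define a new time $\tau$ by $d\tau/dt=e^{\mu-s}$, $\tau(0)=0$. By (\ref{scal}),
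\begin{equation}\label{resc}
\tilde z_\tau=\Pi F_{\tilde\ep}(\tilde z),\qquad(s,\mu)_\tau=(1-\Pi)F_{\tilde\ep}(\tilde z).
\end{equation}
Proposition \ref{p1} applies to this equation while $\|\tilde z\|_{k_0}\le1$. The following statement is uniform in $\alpha$.

\begin{prop}\label{p2}
There are $k_1,\delta_1,\ep_1>0$, depending only on $N$, such that if $\|\tilde z(0)\|_{k_1}\le\delta_1$ and $\tilde\ep(0)\le\ep_1$, then $T_*=\infty$ and (\ref{round}), (\ref{rad}) hold.
\end{prop}

\noindent{\it Proof } {\it Step 1: the linear problem.} We have $F_0(0)=(1,-d/2)$. The variation of $\kappa$ at the unit sphere is $-(d+\Delta_\omega)f$, so $L=DF_0(0)$ is given by
$$L(f,h)=\Big(h-f,\ \tfrac12\Delta_\omega f-\tfrac d2(h-f)\Big).$$
The equation $v_\tau=Lv$ is the damped wave equation
$$f_{\tau\tau}+\big(1+\tfrac d2\big)f_\tau-\tfrac12\Delta_\omega f=0,\qquad h=f_\tau+f .$$
On functions of mean zero, the eigenvalues $\lambda$ of $-\Delta_\omega$ satisfy $\lambda\geq d$. The roots of $x^2+(1+d/2)x+\lambda/2$ are $-1$ and $-d/2$ when $\lambda=d$, and have real part at most $-\gamma_0$ when $\lambda\ge d$. For large $\lambda$ they are complex, with real part $-(d+2)/4$. Hence for $\gamma<\gamma_0$ and all $j$,
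\begin{equation}\label{dec}
\|e^{\tau L}\Pi v\|_j\le C_{\gamma}e^{-\gamma\tau}\|v\|_{j+1}.
\end{equation}
By rotation invariance $\Pi F_\ep(0)=0$. So (\ref{cons}) gives, for each $j$, an index $j'>j$ such that
\begin{equation}\label{rem}
\|\Pi F_{\tilde\ep}(\tilde z)-L\tilde z\|_{j+1}\le C(\|\tilde z\|_{j'}+\tilde\ep^2)\|\tilde z\|_{j'}\qquad\mbox{if }\|\tilde z\|_{j'}\le1 .
\end{equation}

{\it Step 2: global existence.} Fix $\gamma=\frac34\gamma_0$, and let $l$ be the index $j'$ for $j=k_0$. Let $C_0$ be the constant of Proposition \ref{p1}(a) for (\ref{resc}) on the set $\|\tilde z\|_{k_0}\le1$. Since $C_0$ does not depend on $k$, we can choose $k\ge k_0^2$ with $k>l+1$ and
$$\frac{l-k_0}{k-1-k_0}\,(\gamma+C_0)\le\frac\gamma4 .$$
Put $k_1=k+1$ and $A=4\max\{C_\gamma,1\}$. Consider the maximal interval on which
\begin{equation}\label{boot}
\|\tilde z(\tau)\|_{k_0}\le A\delta_1e^{-\gamma\tau}.
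\end{equation}
For small $\delta_1,\ep_1$ we have $s_\tau\ge1/2$ on this interval, so $\tilde\ep^2\le\ep_1^2e^{-\tau}$. By (\ref{high}), $\|\tilde z\|_{k-1}\le2C_k\delta_1e^{C_0\tau}$. Interpolating with (\ref{boot}), we get
$$\|\tilde z\|_l\le C\delta_1e^{-3\gamma\tau/4},$$
with $C$ independent of $\delta_1,\ep_1$. The right side of (\ref{rem}) with $j=k_0$ is thus at most $C(\delta_1+\ep_1^2)\delta_1e^{-3\gamma\tau/2}$. Duhamel's formula and (\ref{dec}) give
$$\|\tilde z(\tau)\|_{k_0}\le\big(C_\gamma+C(\delta_1+\ep_1^2)\big)\delta_1e^{-\gamma\tau}\le\tfrac12A\delta_1e^{-\gamma\tau}$$
for small $\delta_1,\ep_1$. The derivatives of $s$ and $\mu$ are bounded. By Theorem \ref{t1}(i), the solution therefore exists and satisfies (\ref{boot}) for all $\tau\ge0$.

{\it Step 3: asymptotics.} Now (\ref{high}) shows that every Sobolev norm of $\tilde z$ is $O(e^{C_0\tau})$. By interpolation with (\ref{boot}), every such norm is $O(e^{-\gamma_0\tau/2})$. So the right side of (\ref{rem}) is $O(e^{-\gamma_0\tau})$ for each $j$. Duhamel's formula then gives $\|\tilde z\|_j=O(e^{-\gamma\tau})$ for all $j$ and all $\gamma<\gamma_0$.

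It follows that $(s,\mu)_\tau=(1,-d/2)+O(e^{-\gamma\tau})$. Thus $s-\tau$ and $\mu+d\tau/2$ converge, at the rate $e^{-\gamma\tau}$. This proves (\ref{round}) with some constant $c>0$ in place of $c_\infty$. Also $dt/d\tau=e^{s-\mu}\to\infty$, so $T_*=\infty$. The energy $2\ep\int_\Gamma p\,\bn\cdot S(p\bn)\,dS$ is conserved and tends to $2\ep|\Sd|c^2$, so $c=c_\infty$. Finally,
$$\frac{dR}{dt}=e^\mu s_\tau=c_\infty R^{-d/2}(1+o(1)),$$
which gives (\ref{rad}). $\square$

\medskip
\noindent{\it Proof of Theorem \ref{t3} } The first component of $F_\ep(0)$ is positive for every $\ep>0$, since it is the energy of the unit spherical peakon divided by $2\ep|\Sd|$. It is also continuous in $\ep$. So in (\ref{resc}) we have $s_\tau\ge c>0$ while $\|\tilde z\|_{k_0}$ is small and $\ep_1\le\tilde\ep\le\tilde\ep(0)$. During this stage Proposition \ref{p1}(b) gives
$$\|\tilde z(\tau)\|_{k_1}\le Ce^{C\tau}\|\tilde z(0)\|_{k_1+2}.$$
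Take $k=k_1+2$ and $\delta$ small. Then within a bounded time $\tau$ we reach $\tilde\ep\le\ep_1$ with $\|\tilde z\|_{k_1}\le\delta_1$, and Proposition \ref{p2} applies. $\square$

\medskip
In the plane the initial curve need not be close to a circle.

\begin{thm}\label{t4}
Let $N=2$. Let $\Gamma_0$ be a smooth simple closed curve enclosing the origin, and let $p_0>0$ be a smooth function on $\Gamma_0$ with
\begin{equation}\label{conv}
\kappa>\sqrt2\,|\nabla_\Gamma\log p_0|\qquad\mbox{on }\Gamma_0 .
\end{equation}
Then there is $\alpha_0>0$ such that for $0<\alpha\le\alpha_0$ the sheet with data $(\Gamma_0,p_0)$ is global and satisfies (\ref{round}) and (\ref{rad}).
\end{thm}

\noindent{\it Remark 5.3 } Condition (\ref{conv}) holds for every curve of positive curvature with constant amplitude. By (\ref{scal}), the theorem also applies for fixed $\alpha$ to all large dilates of $(\Gamma_0,p_0)$.

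\medskip
\noindent{\it Proof } It suffices to show that the solution $z^0$ of (\ref{gsd}) is global, with $\Pi z^0(t)\to0$ in $C^\infty$. Indeed, we can then fix a time at which $\|\Pi z^0\|_{k_1}\le\delta_1/2$. By Theorem \ref{t2}, the hypotheses of Proposition \ref{p2} hold for $z^\alpha$ at that time when $\alpha$ is small.

We solve (\ref{gsd}) by the classical hodograph method. Parametrize a convex curve by the angle $\theta$ of its normal. Let $H(\theta,t)$ be its support function and $\rho=H+H_{\theta\theta}=1/\kappa$. Along normal trajectories $d\theta/dt=-p_\theta/\rho$. With $p=e^{-\sigma}$, the flow (\ref{gsd}) therefore reads
\begin{equation}\label{supp}
H_t=p,\qquad 2\rho\,\sigma_t=p\,(1-2\sigma_\theta^2).
\end{equation}
Condition (\ref{conv}) says that $\rho_0>0$ and $2\sigma_0'(\theta)^2<1$. Thus the curve $\sigma=\sigma_0(\theta)$ is spacelike for the linear wave equation
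\begin{equation}\label{hod}
T_{\sigma\sigma}-3T_\sigma=2T_{\theta\theta},\qquad\theta\in\R/2\pi\mathbb Z .
\end{equation}
Let $T$ be the smooth solution in $\sigma\ge\sigma_0(\theta)$ with Cauchy data
$$T=0,\qquad T_\sigma=\frac{2\rho_0e^{\sigma_0}}{1-2\sigma_0'^2}\qquad\mbox{on }\sigma=\sigma_0(\theta).$$
The functions $W_\pm=T_\sigma\pm\sqrt2\,T_\theta$ are positive on the initial curve and satisfy
$$(\partial_\sigma\mp\sqrt2\,\partial_\theta)W_\pm=\tfrac32(W_++W_-).$$
Hence they stay bounded below by a positive constant. So $T(\theta,\sigma)=t$ defines a smooth function $\sigma(\theta,t)$ for all $t\ge0$, with $\sigma_t=1/T_\sigma$ and $\sigma_\theta=-T_\theta/T_\sigma$. Put
$$p=e^{-\sigma},\qquad H=H_0+\int_0^tp\,dt',\qquad\hat\rho=\frac p2\Big(T_\sigma-\frac{2T_\theta^2}{T_\sigma}\Big)=\frac{p\,W_+W_-}{2T_\sigma}>0 .$$
Differentiating $T(\theta,\sigma(\theta,t))=t$ twice in $\theta$ gives
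$$T_\sigma\sigma_{\theta\theta}=-(T_{\theta\theta}+2\sigma_\theta T_{\theta\sigma}+\sigma_\theta^2T_{\sigma\sigma}).$$
With this and (\ref{hod}) we compute
$$
\hat\rho_t=\frac p{2T_\sigma}\Big(T_{\sigma\sigma}-2T_{\theta\theta}-T_\sigma(1-2\sigma_\theta^2+2\sigma_{\theta\theta})\Big)
=p\,(1+\sigma_\theta^2-\sigma_{\theta\theta})=p+p_{\theta\theta}.
$$
Since $\hat\rho=\rho_0$ at $t=0$, we get $\hat\rho=H+H_{\theta\theta}$. So $H>0$ is the support function of a strictly convex curve enclosing the origin, and (\ref{supp}) holds for all $t\ge0$.

The Fourier mode $e^{i\ell\theta}$ of (\ref{hod}) has exponents $x$ with $x^2-3x+2\ell^2=0$. They are $0$ and $3$ for $\ell=0$, they are $1$ and $2$ for $|\ell|=1$, and they have real part $3/2$ for $|\ell|\ge2$. Hence $T=Ae^{3\sigma}+O(e^{2\sigma})$, with all derivatives, and $A>0$ because $T_\sigma>0$. Consequently, in every $C^j$ norm in $\theta$,
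$$p=(A/t)^{1/3}\big(1+O(t^{-1/3})\big),\qquad H=\tfrac32A^{1/3}t^{2/3}\big(1+O(t^{-1/3})\big).$$
This shows that $\Pi z^0(t)\to0$ in $C^\infty$. $\square$

\section*{Appendix: proof of Theorem 1}

{\it Existence.} Let $P_n$ be the projection onto spherical harmonics of degree at most $n$. Solve the ordinary differential equation $z_t=P_nF_\ep(z)$ with $z(0)=P_nz_0$. The operator $P_n$ is an orthogonal projection in $L^2$ that commutes with rotations, so the proof of Proposition \ref{p1}(b) applies, uniformly in $n$.

As long as $\|z-P_nz_0\|_{k_0}\le1$, all Sobolev norms are therefore bounded, and $\|z(t)-P_nz_0\|_{k_0}\le Ct$ by (\ref{cons}). So the approximations exist on a common interval, and a subsequence converges to a smooth solution. If $\|z\|_{k_0}$ stays bounded up to a finite time, then by (\ref{high}) so do all norms, and the solution continues. Uniqueness in (i) follows from (ii), since $\bu$ determines $\Gamma$ and $p$.

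\medskip
{\it The sheet solves (EP).} The field $\bu$ is Lipschitz, belongs to $H^1$, and satisfies
$$\langle\bu,\bv\rangle_\alpha=2\ep\int_\Gamma p\,\bv\cdot\bn\,dS\qquad\mbox{for }\bv\in H^1 .$$
Along the flow, the derivative of $\bn\,dS$ is $((\dv\bu)\bn-(\nabla\bu)^\top\bn)\,dS$. This holds with either trace of $\nabla\bu$, hence with the average. By (\ref{sheet}),
\begin{equation}\label{mom}
\frac d{dt}(p\,\bn\,dS)=-p\,\{\nabla\bu\}^\top\bn\,dS .
\end{equation}
Off $\Gamma$ we have $\sum_j\partial_j\Theta_{ij}=0$. Across $\Gamma$ the tangential derivatives of $\bu$ are continuous, and $\alpha\partial_{\bn}\bu$ jumps by $-2\ep p\bn$. So $\sum_j\Theta_{ij}n_j$ jumps by $2\ep p\,\bn\cdot\{\partial_i\bu\}$, and
$$\int_{\R^N}\Theta:\nabla\phi\,dx=-2\ep\int_\Gamma p\,\phi\cdot\{\nabla\bu\}^\top\bn\,dS .$$
Differentiating $\langle\bu,\phi\rangle_\alpha=2\ep\int_\Gamma p\,\phi\cdot\bn\,dS$ in time and using (\ref{mom}), we obtain (\ref{weak}).

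The energy is $2\ep\iint g(X-X')\,p\bn\cdot p'\bn'\,dS\,dS'$. By symmetry, the motion of $X$ and $X'$ contributes $4\ep\int_\Gamma p\,\bu\cdot\{\nabla\bu\}^\top\bn\,dS$ to its derivative. By (\ref{mom}), the change of $p\bn\,dS$ contributes the opposite amount.

\medskip
{\it Uniqueness.} We use Lagrangian coordinates, as in the one-dimensional theory of \cite{DKT}. Let $\bu$ be any Lipschitz weak solution, $\Phi$ its bi-Lipschitz flow, and $D=\partial_t+\bu\cdot\nabla$. For $\psi\in C_0^\infty(\R^N;\R^N)$ and $\eta\in C_0^\infty([0,T))$ put $\phi=\eta(t)\,\psi\circ\Phi^{-1}$. Then $\phi$ is Lipschitz, $D\phi=\eta'\,\psi\circ\Phi^{-1}$, and in the sense of distributions
$$\partial_kD\phi=D\partial_k\phi+\partial_k\bu\cdot\nabla\phi .$$
Let $\phi_\delta$ be a mollification of $\phi$ in $x$. Friedrichs' commutator lemma, applied to $\phi$ and to $\partial_k\phi$, gives $D\phi_\delta\to D\phi$ in $L^1(0,T;H^1)$. So $\phi$ is admissible in (\ref{weak}), and for almost every $t$
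$$\langle\bu(t),\psi\circ\Phi^{-1}\rangle_\alpha=\langle\bu_0,\psi\rangle_\alpha+\int_0^t\!\int_{\R^N}\Theta:\nabla(\psi\circ\Phi^{-1})\,dx\,dt' .$$
With $U=\bu\circ\Phi$ and $Z=\nabla\Phi$ this reads
$$
\int\big(U\cdot\psi+\alpha\,\nabla UZ^{-1}:\nabla\psi Z^{-1}\big)\det Z\,dx=\langle\bu_0,\psi\rangle_\alpha+\int_0^t\!\int Q(Z,U,\nabla U):\nabla\psi\,dx\,dt',
$$
where $Q$ is smooth in $Z$ and quadratic in $(U,\nabla U)$. By density this holds for all $\psi\in H^1$.

Let $\tilde U,\tilde Z$ come from a second solution with the same initial value. The quantities $Z$, $Z^{-1}$, $U$, $\nabla U$ and their counterparts are bounded. Subtracting the two identities and taking $\psi=(U-\tilde U)(t)$ gives
$$
\|(U-\tilde U)(t)\|_{H^1}\le C\|(Z-\tilde Z)(t)\|_{L^2}+C\int_0^t\big(\|U-\tilde U\|_{H^1}+\|Z-\tilde Z\|_{L^2}\big)\,dt' .
$$
Since $Z-\tilde Z=\int_0^t\nabla(U-\tilde U)\,dt'$, Gronwall's lemma gives $U=\tilde U$. Hence the two flows coincide, and so do the two solutions. $\square$

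\end{document}
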